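# Online Vertex-Connectivity Network Design with Near-Linear Dependence on the Requirement

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time $O(k\log^{20}n)$-competitive algorithm for online vertex-connectivity survivable network design, where $k$ is the largest requirement. No $\mathrm{poly}(k,\log n)$-competitive algorithm was known, even for $k=3$. The result is also new offline, where it lowers the dependence on $k$ in the $O(k^3\log n)$-approximation of Chuzhoy and Khanna from cubic to linear, at the price of more logarithmic factors. The algorithm also handles element connectivity, connectivity between vertex sets, and prescribed scenarios of vertex and edge failures.

## 1. Introduction

In the vertex-connectivity survivable network design problem (VC-SNDP), we are given a simple undirected graph $G_0$ with $n$ vertices, $m$ edges and nonnegative edge costs $c$. A request $(s,t,r)$ asks for $r$ internally vertex-disjoint $s$–$t$ paths. We seek a cheapest subgraph satisfying all requests. Its cost is $\mathrm{OPT}$, and $k$ is the largest $r$.

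In the online problem, the graph is known and the requests arrive one at a time. Each must be satisfied on arrival by irrevocably buying edges. We assume that every request is feasible in $G_0$ and that the adversary is oblivious.

### Previous results

For *edge* connectivity, Gupta, Krishnaswamy and Ravi [GKR] gave an $\tilde O(k\log^3 n)$-competitive algorithm in 2009. For vertex connectivity, only special cases were known.

- Naor, Panigrahi and Singh [NPS] gave a single-source algorithm that provides a $1/(2+\varepsilon)$ fraction of the requested connectivity.
- Long, Mahabadi and Tarnawski [LMT] recently gave an $\tilde O(\log^3 n)$-competitive algorithm for requirements in $\{1,2\}$. They also obtained the ratio $O((k+\log n)\log n)$ when a $k$-connected spanning subgraph is free and requests ask for connectivity $k+1$.

The paper [LMT] calls a polynomial-time $\mathrm{poly}(k,\log n)$-competitive algorithm for general VC-SNDP "a central open problem". It also shows that no online algorithm has a $\mathrm{polylog}(n)$ ratio independent of $k$.

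Offline, the best known ratio is $O(k^3\log n)$, obtained by Chuzhoy and Khanna [CK] in 2009. The problem is $k^{\Omega(1)}$-hard to approximate [CCK].

### New results

**Theorem 1.** *Online VC-SNDP has a randomized polynomial-time algorithm that satisfies every request on arrival and has expected cost $O(k\log^{20}n)\cdot\mathrm{OPT}$. The algorithm need not know $k$.*

We prove a more general statement. A *general request* $(S,T,r,U,Y)$ consists of disjoint vertex sets $S,T$, an integer $r\ge1$, a vertex set $U\supseteq S\cup T$, and a set $Y$ of failed vertices and edges. A subgraph $H$ satisfies it if $H-Y$ contains $r$ edge-disjoint $S$–$T$ paths, no two of which share a vertex outside $U$. The *width* of the request is $r+|Y|$.

**Theorem 2.** *Given an upper bound $q$ on the number of distinct general requests, there is a randomized polynomial-time online algorithm that satisfies every request on arrival and has expected cost $O(k\log^{20}(nq))\cdot\mathrm{OPT}$. Here $k$ is the largest width, which the algorithm need not know.*

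Theorem 1 is the case $S=\{s\}$, $T=\{t\}$, $U=\{s,t\}$, $Y=\emptyset$ and $q=n^3$. Taking $U$ to be the set of terminals gives element connectivity. With polynomially many requests, we obtain the ratio $O(k\log^{20}n)$, online and in polynomial time, for each problem below.

| Problem | Previous ratio |
|---|---|
| Online VC-SNDP | no $\mathrm{poly}(k,\log n)$ bound for $k\ge3$ |
| Offline VC-SNDP | $O(k^3\log n)$ [CK] |
| Offline edge connectivity between sets | $O(k^3\log k\log^7n)$ [CLLZ] |
| Offline scenarios of at most $k$ failed edges | $\tilde O(k^2\log^2n)$ in time $n^{O(k)}$, or $O(k^4\log^7n)$ in polynomial time [CJ] |

The offline ratios are improved once $k$ exceeds a fixed power of $\log n$. For VC-SNDP, $k\ge\log^{10}n$ suffices. We have not optimized the exponent 20.

### Method

We follow the scheme that Grigorescu, Lin and Quanrud [GLQ] used for online directed spanners, which builds on [BN, CEKP]. They rewrite a flow LP as a covering LP and solve it online, making every call to the separation oracle double a variable. They then round on a fixed forest that holds all candidate junction trees. The side constraint of a request is expressed by which leaves are admissible.

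Their side constraint bounds the length of a path. Ours is that the path must avoid a set $X$ of failed vertices. The obstacle is that deleting $X$ can leave $\Theta(n)$ components, and so $2^{\Theta(n)}$ cuts to cover.

Our new ingredient associates with $X$ only $|X|\cdot\mathrm{polylog}(n)$ *marked* vertices (Section 3). For every red–blue colouring of the marks, we show that each surviving LP path contains a stretch that is far from $X$, with cheap access to red at one end and to blue at the other (Section 4). Being far from $X$, this stretch can be rerouted through the forest. A union bound over the colourings finishes the proof (Sections 5 and 6).

Several other ideas are borrowed.

- Promoting congested vertices to a higher level comes from the low-degree hierarchy of Duan and Pettie [DP]. Distance-sensitive hierarchies appear in [DGR, VF].
- Lengthening instead of deleting is the idea behind moving cuts (see [HRG]). We implement it with greedy spanners [ADDJS] and exponential weights [AAP].
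- Covering the bipartitions of a few components is used for edge failures in [GKR, CLLZ].
- Section 5 is a version of the tree rounding of [GKoR] and its online and set-connectivity variants [AAABN, NPS, CGL].

Apart from basic network flow theory, the only result we use without proof is the following standard one.

**Fact 3 (padded partitions [Bar, CKR]).** *There is an absolute integer constant $C_0\ge1$ with the following property. Given a metric on at most $N$ points, where $N\ge 2$ and infinite distances are allowed, and given $\alpha>0$ and $\delta\in(0,1/2]$, one can sample in polynomial time a partition into parts of diameter at most $C_0\alpha(\log_2N)/\delta$. Each fixed closed ball of radius $\alpha$ lies inside one part with probability at least $1-\delta$.*

## 2. Reduction to a rounding theorem

For a vector $x$ and a set $C$, write $x(C)=\sum_{e\in C}x_e$.

**Theorem 4 (online rounding).** *Let $N=2^\lambda\ge16$. Let $G=(V,E)$ be a simple graph with no isolated vertices and $|V|,|E|\le N$. There is a randomized polynomial-time online algorithm that receives a fixed sequence of pairs $(x,k)$, in which $x\in[1/N,\infty)^E$ and $k\in\{1,\dots,N\}$ never decrease. It maintains a growing set $H\subseteq E$ with the following properties at every time.*

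1. $\mathbb E|H|=O(k\lambda^{19})\,x(E)$.
2. *Fix, independently of the algorithm's coins, disjoint sets $S,T\subseteq V$ and nonnegative weights $f$ on at most $N$ simple $S$–$T$ paths, with total weight at most $x_e$ through each edge $e$. With probability at least $1-4/N$, the following holds for all $X\subseteq V$ with $|X|\le k$ simultaneously: if the paths avoiding $X$ have total weight at least 1, then $H-X$ contains an $S$–$T$ path.*

**Proof of Theorem 2 from Theorem 4.** Ignore repeated requests, and let $W=n+m+q$.

*Cost classes.* When a request arrives, use minimum-cost flow to compute the cost $o$ of satisfying it alone. If $o=0$, buy that solution. Otherwise put the request in the class $p\in\mathbb Z$ with $W^p<o\le W^{p+1}$. Each class is served separately.

The optimum $\mathrm{OPT}_p$ of a nonempty class satisfies
$$W^p<\mathrm{OPT}_p\le\min\{\mathrm{OPT},W^{p+2}\}.$$
If $p^*$ is the largest nonempty class, then
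$$\sum_p\mathrm{OPT}_p\le2\,\mathrm{OPT}+\sum_{p\le p^*-2}W^{p+2}\le4\,\mathrm{OPT}.\tag{1}$$

*Unit costs.* Fix a class $p$ and let $\kappa=W^{p-1}$. Delete the edges of cost above $W^{p+2}$, which no optimal solution of the class uses, and then delete isolated vertices. Replace each remaining edge $e$ by a path of $\lfloor c(e)/\kappa\rfloor+2$ edges. The resulting graph $G=(V,E)$ has at most $W^5$ vertices and at most $W^5$ edges. Let $N$ be the least power of two with $N\ge W^5$.

Represent a failed edge by an inner vertex of its path. Every edge of $G$ has an end outside $U$, so a request now simply asks for $r$ paths from $S$ to $T$ in $G-Y$ that are disjoint outside $U$. We buy an original edge once its whole path is in $H$, and so pay at most $\kappa|H|$. The optimum of the class gives a feasible set $F\subseteq E$ with
$$|F|\le\mathrm{OPT}_p/\kappa+2m\le3\,\mathrm{OPT}_p/\kappa.$$

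*The online LP.* Start with $x_e=1/N$ for all $e$. When a request arrives, test whether $G-Y$ carries an $S$–$T$ flow of value $r$, with edge capacities $x$ and capacity 1 on the vertices outside $U$. If it does not, a minimum cut consists of vertices $X'\subseteq V\setminus U$ and edges $C$ with $x(C)<r-|X'|$. Double $x_e$ for every $e\in C$, and test again.

Feasibility of $F$ gives $|F\cap C|\ge r-|X'|$. So a doubling step raises $x(E)$ by less than the number of edges of $F$ that it doubles. An edge is doubled only while $x_e<r\le N$, hence at most $2\lambda$ times. There are therefore at most $2\lambda N$ steps in total, and
$$x(E)\le1+2\lambda|F|.\tag{2}$$

When the test succeeds, decompose the flow into weights $f$ on at most $N$ simple paths. Both $x$ and $f$ are deterministic functions of the request sequence.

*Rounding.* Pass $x$ and the largest width so far to Theorem 4. Suppose $H$ does not satisfy the request. By the max-flow min-cut theorem, some $X'\subseteq V\setminus U$ with $|X'|\le r-1$ meets every $S$–$T$ path of $H-Y$. But $X=X'\cup Y$ has size at most $k$, and the paths of $f$ avoiding it have weight at least $r-|X'|\ge1$. So this happens with probability at most $4/N$.

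If it does happen, buy the cheapest solution for this request alone. These repairs cost at most $(4q/N)\,\mathrm{OPT}\le\mathrm{OPT}$ in expectation. By (2), the other purchases for class $p$ cost $O(k\lambda^{20})\,\mathrm{OPT}_p$ in expectation. Summing with (1) proves the theorem. ∎

The rest of the paper proves Theorem 4.

## 3. Levels, bundles and marks

Everything in this section is built once, from $G$ alone.

A *scale* is one of the $\Lambda=\lambda+1$ numbers $1,2,4,\dots,N$. Set
$$L=2\lambda,\quad\gamma=5\lambda,\quad D=8C_0\lambda\Lambda,\quad\rho=8D,\quad R=2\rho+8,\quad\varepsilon=\frac1{16\gamma R\Lambda}.$$
Thus $D,\rho,R=\Theta(\lambda^2)$ and $1/\varepsilon=\Theta(\lambda^4)$.

Given vertex weights $\ell\ge0$ and a scale $\sigma$, the *$\sigma$-length* of an edge $uv$ is
$$\frac1\sigma+\frac{\ell(u)+\ell(v)}2 .$$

### 3.1 The hierarchy

Let $B_0=V$. For $j=0,\dots,L-1$ we construct weights $\ell_j$, an auxiliary graph $\Gamma_{j,\sigma}$ on the vertex set $B_j$ for each scale $\sigma$, and a set $B_{j+1}\subseteq V$.

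If $B_j=\emptyset$, put $\ell_j=0$. Otherwise start with $\ell_j(v)=1/(4\gamma N)$ for all $v\in V$, and with all $\Gamma_{j,\sigma}$ edgeless. Repeat the following step as long as possible.

> Find a scale $\sigma$ and vertices $u,v\in B_j$ that are more than $2\lambda$ hops apart in $\Gamma_{j,\sigma}$, but are joined in $G$ by a path of $\sigma$-length at most $R$ under the current weights $\ell_j$. Add the edge $uv$ to $\Gamma_{j,\sigma}$, and call that path its *route*. Multiply the weight of every vertex of the route by $1+\varepsilon$.

Then put each $v\in V$ into $B_{j+1}$ independently with probability $\min\{1,\gamma\ell_j(v)\}$. The sets $B_j$ need not be nested.

Let $d_{j,\sigma}$ be the shortest-path metric of $G$ for $\sigma$-lengths under the final weights $\ell_j$. The following properties are immediate.

- **(M1)** A path of $\sigma$-length at most $\alpha$ has at most $\alpha\sigma$ edges.
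- **(M2)** If $\tau\le\sigma$, then $d_{j,\sigma}\le d_{j,\tau}\le(\sigma/\tau)\,d_{j,\sigma}$.
- **(M3)** A path with at most $\sigma$ vertices and $\ell_j$-weight at most 1 has $d_{j,\sigma}$-diameter at most 2.

**Lemma 5.** *For every level $j$:*

1. *If $u,v\in B_j$ and $d_{j,\sigma}(u,v)\le R$, then $u$ and $v$ are at most $2\lambda$ hops apart in $\Gamma_{j,\sigma}$.*
2. *There are at most $2\Lambda|B_j|$ steps, and $\gamma\,\ell_j(V)\le|B_j|/2$.*
3. *Every vertex lies on $O(\lambda^5)$ routes of level $j$.*

*Proof.* Assume $B_j\ne\emptyset$. Part 1 is the stopping condition.

Every cycle of $\Gamma_{j,\sigma}$ has more than $2\lambda+1$ edges. Suppose this graph had at least $2|B_j|$ edges. Repeatedly deleting vertices of degree at most 2 would leave a nonempty subgraph of minimum degree at least 3. A breadth-first search of depth $\lambda$ in that subgraph would find more than $2^\lambda=N$ vertices, which is impossible. This bounds the number of steps.

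When it is chosen, a route has weight at most $2R$, so each step raises $\ell_j(V)$ by at most $2R\varepsilon$. Hence
$$\gamma\,\ell_j(V)\le\tfrac14+4\gamma R\varepsilon\Lambda|B_j|=\tfrac14+\tfrac14|B_j|\le\tfrac12|B_j|.$$

Finally, a vertex joins a route only while its weight is at most $2R$. It therefore joins at most $1+\log_{1+\varepsilon}(8R\gamma N)=O(\lambda^5)$ routes. ∎

For each $j$ and $\sigma$, apply Fact 3 independently $5\lambda$ times to the hop metric of $\Gamma_{j,\sigma}$, with $\alpha=2\lambda$ and $\delta=1/2$. Choose one vertex of each part as its centre. The *$(j,\sigma)$-centres* of $h\in B_j$ are the centres of the $5\lambda$ parts containing $h$. Each is $O(\lambda^2)$ hops from $h$.

Let $\mathcal A_1$ be the event that both of the following hold:

- $B_L=\emptyset$;
- for all $j$ and $\sigma$, any $u,v\in B_j$ with $d_{j,\sigma}(u,v)\le R$ have a common $(j,\sigma)$-centre.

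By Lemma 5, $\mathbb E|B_L|\le N2^{-L}=1/N$, and the second condition fails with probability at most $L\Lambda N^2\,2^{-5\lambda}\le1/N$. So $\Pr[\mathcal A_1]\ge1-2/N$.

### 3.2 Bundles and marks

Let $h_{j,\sigma}(z)$ be a fixed vertex of $B_j$ nearest to $z$ in $d_{j,\sigma}$, if there is one at finite distance.

The *bundle* $\mathrm{Bun}(z,\sigma)$ is a set of edges of $G$. For each level $j<L$ with $d_{j,\sigma}(z,B_j)\le2$, and with $h=h_{j,\sigma}(z)$, it contains:

- a $d_{j,\sigma}$-shortest path from $z$ to $h$;
- for each $(j,\sigma)$-centre of $h$, the routes of all edges on a fewest-hop path of $\Gamma_{j,\sigma}$ from $h$ to that centre.

By (M1), each such route has at most $R\sigma$ edges. Therefore
$$|\mathrm{Bun}(z,\sigma)|\le L\bigl(2\sigma+5\lambda\cdot O(\lambda^2)\cdot R\sigma\bigr)=O(\lambda^6\sigma).\tag{3}$$

The *marks* of a vertex $w$ are:

- both ends of every route, of any level and scale, that contains $w$;
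- the $(j,\sigma)$-centres of $h_{j,\sigma}(w)$, for all $j$ and $\sigma$ for which this vertex is defined.

Let $M(X)$ be the set of all marks of vertices of $X$. By Lemma 5,
$$|M(X)|=O(\lambda^6|X|).\tag{4}$$

Bundles do not depend on $X$. Nevertheless, near $X$ they lead to marks of $X$ without touching $X$. From now on, a path may consist of a single vertex.

**Lemma 6.** *Assume $\mathcal A_1$. Let $z\notin X$ satisfy $d_{j,\sigma}(z,X)\le\rho+2$. Suppose that either $z\in B_j$, or $d_{j,\sigma}(z,B_j)\le2<d_{j,\sigma}(z,X)$. Then some path in $\mathrm{Bun}(z,\sigma)$ joins $z$ to $M(X)$ and avoids $X$.*

*Proof.* Write $d=d_{j,\sigma}$ and $h=h_{j,\sigma}(z)$. The bundle's path from $z$ to $h$ avoids $X$: in the first case it is trivial, and in the second it has length at most $2<d(z,X)$.

Choose $w\in X$ with $d(z,w)\le\rho+2$, and let $h'=h_{j,\sigma}(w)$. Then $d(h',w)\le d(h,w)\le\rho+4$, so $d(h,h')\le R$. By $\mathcal A_1$, the vertices $h$ and $h'$ have a common centre. This centre is a mark of $w$.

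Follow the bundle's routes from $h$ to that centre. If none of them meets $X$, we are done. Otherwise, stop at the start of the first route that meets $X$. We have reached this vertex without touching $X$, and it is a mark because it is an end of that route. ∎

## 4. The structure of a surviving path

Fix $S$, $T$ and $f$ as in Theorem 4. An *interval* is a nonempty set of consecutive vertices on one of the paths of $f$. Let $\mathcal A_2$ be the event that, for every interval $Q$ and every $j<L$,
$$Q\cap B_{j+1}=\emptyset\ \Longrightarrow\ \ell_j(Q)\le1.$$

The paths do not depend on the hierarchy, and $B_{j+1}$ is sampled after $\ell_j$ is fixed. So a given pair $(Q,j)$ violates this implication with probability at most $e^{-\gamma}\le N^{-5}$. There are at most $N^3L\le N^4$ pairs, and hence $\Pr[\mathcal A_2]\ge1-1/N$.

For the rest of this section, assume $\mathcal A_1$ and $\mathcal A_2$. Fix $X\subseteq V$ and a partition $M(X)=M_{\rm red}\sqcup M_{\rm blue}$. Put
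$$Z_{\rm red}=S\cup M_{\rm red},\qquad Z_{\rm blue}=T\cup M_{\rm blue}.$$

For $\chi\in\{\text{red},\text{blue}\}$, a vertex $z\notin X$ *has colour $\chi$ at scale $\sigma$* if some path in $\mathrm{Bun}(z,\sigma)$ joins $z$ to $Z_\chi$ and avoids $X$. A vertex may have both colours or neither. Write
$$\mathrm{Ball}_{j,\tau}(z)=\{v:d_{j,\tau}(z,v)\le2\}.$$

**Lemma 7.** *Every path $P$ of $f$ that avoids $X$ is of at least one of the following two types.*

**Short.** *Some edge of $P$ has one end red and the other end blue at scale 1.*

**Long.** *There are a level $j$, a scale $\sigma$, and vertices $z_{\rm red},z_{\rm blue}$ with $d_{j,\sigma}(z_{\rm red},z_{\rm blue})\le2$, such that for each colour $\chi$:*

- *(a) $d_{j,\sigma}(z_\chi,X)>2D$;*
- *(b) for every scale $\tau\le\sigma$, at least $\tau/4$ edges of $P$ have an end in $\mathrm{Ball}_{j,\tau}(z_\chi)$;*
- *(c) for some scale $\tau_\chi\le\sigma$, at least $\tau_\chi/4$ edges of $P$ have an end in $\mathrm{Ball}_{j,\tau_\chi}(z_\chi)$ and also an end, possibly the same one, of colour $\chi$ at scale $\tau_\chi$.*

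*Proof.* Let $P=(v_0,\dots,v_t)$, with $v_0\in S$ and $v_t\in T$. Write $[a,b]=\{v_a,\dots,v_b\}$.

For an interval $Q$, let $\mathrm{lev}(Q)$ be the largest $j$ with $Q\cap B_j\ne\emptyset$. It is less than $L$ by $\mathcal A_1$. Let $\mathrm{sc}(Q)$ be the least scale that is at least $|Q|$, and put $d_Q=d_{\mathrm{lev}(Q),\mathrm{sc}(Q)}$. By $\mathcal A_2$ and (M3),
$$\ell_{\mathrm{lev}(Q)}(Q)\le1,\qquad\text{and $Q$ has $d_Q$-diameter at most 2.}\tag{5}$$

Call $Q$ *dirty* if $Q=\{v_0\}$, or $Q=\{v_t\}$, or $d_Q(Q,X)\le\rho$. The distance to the empty set is infinite. A dirty interval is *minimal* if no proper subinterval is dirty.

*Claim. If $J$ is a minimal dirty interval, then every $z\in J$ has a colour at scale $\mathrm{sc}(J)$.*

The vertex $v_0$ is red and $v_t$ is blue, so assume that $J$ is neither $\{v_0\}$ nor $\{v_t\}$. Let $j=\mathrm{lev}(J)$. By (5), $d_J(z,X)\le\rho+2$ and $d_J(z,B_j)\le2$.

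If $J=\{z\}$, then $z\in B_j$ and Lemma 6 applies.

Otherwise, remove one end of $J$ so that a vertex of $B_j$ remains. The resulting interval $J^-$ has level $j$, has scale at least $\mathrm{sc}(J)/2$, and is not dirty. By (M2), $d_J(J^-,X)>\rho/2$. Then (5) gives $d_J(z,X)>\rho/2-2\ge2$, and Lemma 6 applies again. This proves the claim.

No minimal dirty interval contains another. So they can be listed with strictly increasing left ends and strictly increasing right ends. The list starts with $\{v_0\}$, which we label red, and ends with $\{v_t\}$, which we label blue. Label every other member $J$ with a colour that at least half of its vertices have at scale $\mathrm{sc}(J)$.

Some red interval $J=[a,b]$ is immediately followed in the list by a blue interval $J'=[a',b']$. If $b'=a+1$, then $J=\{v_a\}$ and $J'=\{v_{a+1}\}$, so $P$ is short.

Otherwise, let $Q=[a+1,b'-1]$. Every member of the list has left end at most $a$ or right end at least $b'$. Hence $Q$ contains no minimal dirty interval, and so $Q$ is not dirty. Set
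$$j=\mathrm{lev}(Q),\qquad\sigma=\mathrm{sc}([a,b']),\qquad z_{\rm red}=v_{a+1},\qquad z_{\rm blue}=v_{b'-1}.$$

The interval $[a,b']$ has $|Q|+2$ vertices, so
$$\mathrm{sc}(Q)\le\sigma\le4\,\mathrm{sc}(Q)\qquad\text{and}\qquad\sigma<4(|Q|+1).$$
By (5) and (M2), $d_{j,\sigma}(z_{\rm red},z_{\rm blue})\le2$. Since $Q$ is not dirty, (M2) also gives $d_{j,\sigma}(Q,X)>\rho/4=2D$. This proves (a).

We prove (b) and (c) for red. The argument for blue is its mirror image.

Let $\tau\le\sigma$. By (5) and (M3), the first $\min\{\tau,|Q|\}$ vertices of $Q$ lie in $\mathrm{Ball}_{j,\tau}(z_{\rm red})$. So the first $\min\{\tau,|Q|\}+1$ edges of the subpath $[a,b']$ have an end in this ball. This number is at least $\tau/4$, which proves (b).

For (c), take $\tau_{\rm red}=\mathrm{sc}(J)\le\sigma$. At least $|J|/2\ge\tau_{\rm red}/4$ vertices $v_i\in J$ are red at this scale. The corresponding edges $v_iv_{i+1}$ are among the first $|J|$ edges of $[a,b']$. Since $|J|\le\min\{\tau_{\rm red},|Q|+1\}$, they all have an end in $\mathrm{Ball}_{j,\tau_{\rm red}}(z_{\rm red})$. ∎

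## 5. Online rounding on a forest

Consider a rooted forest with $n_T=N^{O(1)}$ nodes and height at most $\Lambda$. Each node $\mu$ has a capacity $y(\mu)\ge N^{-2}$, which follows a fixed nondecreasing sequence over time. A *flow from $\nu$* travels down to leaves strictly below $\nu$, and must respect the capacities of the nodes strictly below $\nu$.

**Lemma 8.** *A randomized polynomial-time online procedure maintains a growing set of selected nodes with the following properties at every time.*

1. *Each node $\mu$ has been selected with probability $O(\lambda^5)\,y(\mu)$.*
2. *Fix numbers $\varphi(\nu)\ge0$ with $\sum_\nu\varphi(\nu)\ge1/8$, and leaf sets $\mathcal L_{\rm red}(\nu),\mathcal L_{\rm blue}(\nu)$. Suppose that, separately for each $\nu$ and each colour $\chi$, there is a flow of value $\varphi(\nu)$ from $\nu$ to $\mathcal L_\chi(\nu)$. Then, with probability $\Omega(1)$, some $\nu$ has downward paths to both $\mathcal L_{\rm red}(\nu)$ and $\mathcal L_{\rm blue}(\nu)$ on which all nodes other than $\nu$ are selected.*

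*Proof.* Let $A=\lceil\log_2(16n_T)\rceil$. For each node $\nu$ and each $i\in\{0,\dots,A\}$, activate the pair $(\nu,i)$ independently with probability $2^{-i}$. For each active pair, run $2(\Lambda+1)$ independent copies of the following process.

Draw a uniform threshold $\theta(\mu)\in[0,1]$, once, for each node $\mu$ strictly below $\nu$. At any time, define $\hat y(\nu)=1$. For $\mu$ with parent $\mu'$, let $\hat y(\mu)$ be the smaller of $\hat y(\mu')$ and the value $2^iy(\mu)$ rounded up to an integer power of two. The node $\nu$ is always *reached*. A node $\mu$ below it is currently reached if its parent $\mu'$ is currently reached and
$$\theta(\mu)\le\hat y(\mu)/\hat y(\mu').$$
Select a node below $\nu$ the first time it is reached.

*Part 1.* At a fixed time, $\mu$ is reached in a given copy with probability $\hat y(\mu)\le2^{i+1}y(\mu)$. Each value $\hat y$ is a nondecreasing power of two in $[N^{-2},1]$. So the vector of these values on the path from $\nu$ to $\mu$ changes at most $2\lambda\Lambda$ times. The copy has therefore selected $\mu$ with probability $O(\lambda^2)\,2^iy(\mu)$.

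Multiply by the activation probability $2^{-i}$. Then sum over the $O(\lambda)$ ancestors, the $O(\lambda)$ values of $i$, and the $O(\lambda)$ copies.

*Part 2.* Discard the nodes with $\varphi(\nu)<1/(16n_T)$. The remaining values sum to at least $1/16$. For each remaining $\nu$, let $i\le A$ be the least nonnegative integer with $2^i\varphi(\nu)\ge1$. Then $2^{-i}\ge\min\{1,\varphi(\nu)/2\}$. So one of these pairs $(\nu,i)$ is active with probability at least $1-e^{-1/32}$.

Condition on the activations, and fix such an active pair and a colour $\chi$. Rescale the given flow to a unit flow $g$, and let $g(\mu)$ be the amount through $\mu$. Induction down the tree gives $g(\mu)\le\hat y(\mu)$.

In one copy, let $\Xi$ be the sum of $g(l)/\hat y(l)$ over the currently reached leaves $l\in\mathcal L_\chi(\nu)$. Then $\mathbb E\,\Xi=1$. Two leaves $l,l'$ with lowest common ancestor $\mu$ are both reached with probability $\hat y(l)\hat y(l')/\hat y(\mu)$. Hence
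$$\mathbb E\,\Xi^2\le\sum_\mu\frac{g(\mu)^2}{\hat y(\mu)}\le\sum_\mu g(\mu)\le\Lambda+1.$$

By Cauchy–Schwarz, $\Pr[\Xi>0]\ge1/(\Lambda+1)$. So all copies miss $\mathcal L_\chi(\nu)$ with probability at most $e^{-2}$. Both colours are reached with probability at least $1-2e^{-2}>1/2$. ∎

## 6. Proof of Theorem 4

The algorithm builds the hierarchy and the bundles once. It then runs $C_1k\lambda^6$ *trials* in parallel with independent coins, where $C_1$ is a large absolute constant. When $k$ increases, it starts more trials on the current $x$. The set $H$ is the union of the edges bought by all trials.

### 6.1 One trial

**Direct sampling.** Each edge $e$ draws a uniform threshold in $[0,1]$. When $x_e$ reaches the threshold, buy $e$ and the scale-1 bundles of both its ends.

**The forest.** For each level $j<L$ and scale $\sigma$, apply Fact 3 to $d_{j,\sigma}$ with $\alpha=2$ and $\delta=1/(4\Lambda)$. This gives a partition $\Pi_{j,\sigma}$ of $V$ into parts of $d_{j,\sigma}$-diameter at most $D$.

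A *cell* of level $j$ and scale $\tau$ is a part of the common refinement of all $\Pi_{j,\sigma}$ with $\sigma\ge\tau$. Cells of different levels or scales are regarded as distinct. Fix a representative vertex $\mathrm{rep}(\mu)$ in each cell $\mu$.

The forest has two kinds of nodes, and each node carries a set of edges of $G$.

- **Cells.** Cells of scale $N$ are roots and carry no edges. The parent of a cell $\mu$ of level $j$ and scale $\tau<N$ is the cell $\mu'$ of level $j$ and scale $2\tau$ that contains it. The node $\mu$ carries a $d_{j,2\tau}$-shortest path from $\mathrm{rep}(\mu')$ to $\mathrm{rep}(\mu)$.
- **Leaves.** A cell $\mu$ of level $j$ and scale $\tau$ has a leaf child $(\mu,e)$ for every edge $e$ with an end in $\mu$. The leaf carries a $d_{j,\tau}$-shortest path from $\mathrm{rep}(\mu)$ to such an end, the edge $e$, and the scale-$\tau$ bundles of both ends of $e$.

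For a cell $\mu$ of scale $\tau$, define the capacities
$$y(\mu,e)=\frac{4x_e}{\tau},\qquad y(\mu)=\sum_{e\text{ with an end in }\mu}\frac{4x_e}{\tau}.$$
They never decrease and are at least $N^{-2}$. Run Lemma 8 on this forest, and buy the edges carried by every selected node.

All of these objects have size $N^{O(1)}$, so the algorithm runs in polynomial time.

### 6.2 Cost

Fix a level and a scale $\tau$. Each edge has an end in at most two cells. So the capacities of these cells and of their leaf children sum to at most $16\,x(E)/\tau$. By (M1) and (3), each of these nodes carries $O(\lambda^6\tau)$ edges.

There are $O(\lambda^2)$ pairs of a level and a scale. By Lemma 8, the forest therefore buys
$$O(\lambda^2\cdot\lambda^6\cdot\lambda^5)\,x(E)=O(\lambda^{13})\,x(E)$$
edges in expectation. Direct sampling adds $O(\lambda^6)\,x(E)$. Summing over the trials proves part 1 of Theorem 4.

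### 6.3 Connectivity

Fix a time, fix $S,T,f$, and fix a hierarchy satisfying $\mathcal A_1$ and $\mathcal A_2$.

**Lemma 9.** *Let the paths of $f$ avoiding $X$ have weight at least 1, and fix a partition $M(X)=M_{\rm red}\sqcup M_{\rm blue}$. With probability at least an absolute constant $p_0>0$, the edges bought by one trial contain a path from $Z_{\rm red}$ to $Z_{\rm blue}$ that avoids $X$.*

*Proof.* By Lemma 7, either the short paths or the long paths have weight at least $1/2$.

Suppose the short paths do. The edges with one red end and one blue end at scale 1 then have total $x$-value at least $1/2$. With probability at least $1-e^{-1/2}$, direct sampling buys one of them together with its two bundles. These contain the required path.

Now suppose the long paths do, and scale their weights down to total exactly $1/2$. For each long path $P$, fix data $j,\sigma,z_\chi,\tau_\chi$ as in Lemma 7. These data do not depend on the trial's coins.

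*Padding.* Call $P$ *padded* if, for both colours $\chi$ and every scale $\tau$, the set $\mathrm{Ball}_{j,\tau}(z_\chi)$ lies in one part of $\Pi_{j,\tau}$. This has probability at least $1-2\Lambda/(4\Lambda)=1/2$.

The total weight of the padded paths is at most $1/2$ and has expectation at least $1/4$. So it is at least $1/8$ with probability at least $1/3$. Fix partitions for which this is the case.

*Flows in the forest.* Let $P$ be padded. By (M2), the balls around $z_\chi$ grow with the scale. So the level-$j$, scale-$\tau$ cell containing $z_\chi$ contains all of $\mathrm{Ball}_{j,\tau}(z_\chi)$. In particular, $z_{\rm red}$ and $z_{\rm blue}$ lie in the same cell of level $j$ and scale $\sigma$. Call it $\nu(P)$.

For each colour $\chi$, send $f(P)$ units from $\nu(P)$ down to the scale-$\tau_\chi$ cell $\mu$ containing $z_\chi$. Split this amount equally among the leaves $(\mu,e)$ for the edges $e$ given by (c).

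For a fixed colour, the sum of these flows respects the capacities:

- A leaf $(\mu,e)$ of scale $\tau$ receives flow only from paths $P$ containing $e$, and at most $4f(P)/\tau$ from each. Its total is at most $4x_e/\tau$.
- If the flow of $P$ passes through a cell $\mu$ of scale $\tau$, then by (b) at least $\tau/4$ edges of $P$ have an end in $\mu$. So the flow through $\mu$ is at most $4/\tau$ times the total $x$-value of the edges with an end in $\mu$. This bound is $y(\mu)$.

Let $\varphi(\nu)$ be the weight of the padded paths with $\nu(P)=\nu$. Let $\mathcal L_\chi(\nu)$ be the set of leaves they use for colour $\chi$. By Lemma 8, with constant probability some $\nu$ has selected paths to both $\mathcal L_{\rm red}(\nu)$ and $\mathcal L_{\rm blue}(\nu)$.

*The purchased paths avoid $X$.* Take the selected path to a leaf $(\mu,e)\in\mathcal L_\chi(\nu)$, and take a padded path $P$ that put the leaf in this set. Every cell on the selected path contains the vertex $z_\chi$ of $P$.

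The shortest paths carried by the selected nodes form a walk from $\mathrm{rep}(\nu)$ to an end of $e$. Each is a $d_{j,\tau}$-shortest path between two vertices of a scale-$\tau$ cell containing $z_\chi$, for some $\tau\le\sigma$. That cell has $d_{j,\tau}$-diameter at most $D$. So the path stays within $d_{j,\tau}$-distance $2D$ of $z_\chi$, and by (M2) within $d_{j,\sigma}$-distance $2D$. By (a), the walk avoids $X$.

The edge $e$ lies on $P$, so it avoids $X$ too. One of its ends has colour $\chi$ at the scale of $\mu$, and the leaf carries that end's bundle. Hence the purchased edges join $\mathrm{rep}(\nu)$ to $Z_\chi$ while avoiding $X$. This holds for both colours, which proves the lemma. ∎

By (4), the number of pairs consisting of a set $X$ with $|X|\le k$ and a partition of $M(X)$ is at most
$$(N+1)^k\,2^{O(k\lambda^6)}=2^{O(k\lambda^6)}.$$

Given the hierarchy, the trials are independent. For a pair that satisfies the hypothesis of Lemma 9, they all fail with probability at most $(1-p_0)^{C_1k\lambda^6}$. So for large enough $C_1$, with probability at least $1-1/N$, the set $H$ contains the path of Lemma 9 for every such pair.

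Assume this event holds. Let $|X|\le k$, and let the paths of $f$ avoiding $X$ have weight at least 1. Take $M_{\rm red}$ to be the marks reachable from $S\setminus X$ in $H-X$, and $M_{\rm blue}$ to be the other marks. Then $H-X$ contains a path from $S\cup M_{\rm red}$ to $T\cup M_{\rm blue}$. Its last vertex is reachable from $S\setminus X$, so it is not in $M_{\rm blue}$. It therefore lies in $T$, and $H-X$ contains an $S$–$T$ path.

Including the failure probabilities of $\mathcal A_1$ and $\mathcal A_2$, the total failure probability is at most $4/N$. This proves Theorem 4, and with it Theorems 1 and 2. ∎

## 7. What remains open

Some dependence on $k$ is necessary [CCK, LMT], but we do not know whether it must be linear. Our algorithm is randomized and assumes an oblivious adversary, and it does not handle vertex costs. For edge connectivity and for the special cases in [LMT], the earlier algorithms have much smaller logarithmic factors.
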